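\documentclass[11pt]{amsart}
\usepackage{enumerate,amssymb,amsmath}
\usepackage{fullpage}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\veps}{\varepsilon}
\newcommand{\hf}{\hat f}
\newcommand{\hg}{\hat g}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}

\title{Tight models and the Tits alternative for area-preserving surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group satisfies the \emph{Tits alternative} if each of its subgroups is virtually solvable or contains a free group of rank two. This is proved for the group of real-analytic area-preserving diffeomorphisms of the disk, and of every compact genus zero surface with boundary. The new case is that of positive entropy: on any compact surface of genus zero, a group of such diffeomorphisms with an element of positive entropy is virtually cyclic or contains a free group of rank two.
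\end{abstract}

\maketitle

\section{Introduction}

De Carvalho and Paternain~\cite{dCP} showed that a smooth surface diffeomorphism becomes a \emph{tight} homeomorphism when its continua of zero entropy are collapsed. They proposed these models as the counterpart, for individual diffeomorphisms, of Thurston's models for isotopy classes. The purpose of this article is to show that the analogy is strong enough to carry the group theory as well. Two pseudo-Anosov mapping classes either have a common power or have large powers which generate a free group. This dichotomy is the core of the Tits alternative for mapping class groups, due to McCarthy~\cite{Mc} and Ivanov~\cite{Iv}. A corresponding dichotomy is proved here for any two area-preserving diffeomorphisms of a genus zero surface whose horseshoes have invariant manifolds that cross.

The main application is to a conjecture stated by Franks and Handel~\cite{FH}: that finitely generated groups of real-analytic area-preserving diffeomorphisms of a compact surface satisfy the alternative which Tits~\cite{Ti} proved for linear groups. They established it, in genus zero, for groups containing an element of infinite order with zero entropy and sufficiently many periodic points. Here it is established for groups containing an element of positive entropy. Together the two results settle the conjecture for the disk, the annulus and all other genus zero surfaces with boundary, without finite generation. On the sphere they leave open only the groups which consist entirely of periodic maps and pseudo-rotations. Surfaces of positive genus are not treated.

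To my knowledge, earlier results in positive entropy assume either an algebraic relation or a global structure. Katok~\cite{Ka2} studied commuting diffeomorphisms, and his work is used in~\cite{FH} to control centralizers. Hurtado and Xue~\cite{HX} proved a Tits-type alternative for groups of torus diffeomorphisms containing an Anosov map, and Bowden, Hensel and Webb~\cite{BHW} extended it to groups containing a pseudo-Anosov map. There the invariant foliations are supplied by the hypothesis, and the alternative to a free subgroup is that a foliation is preserved. The construction of free groups below follows the same ping-pong principle. Polynomial automorphisms of the plane were treated by Lamy~\cite{La}. Monotone factors have been studied recently in~\cite{BdCH,GT,CGLT}, with other aims.

Most of the work lies in the case where ping-pong fails because two maps have parallel unstable manifolds. These manifolds need not form a foliation or a lamination, and the isotopy classes of the maps may be trivial. The tool which replaces Thurston's theory is a compactness theorem for maps between tight models, in which area plays the part usually played by punctures. (A similar use of area underlies the balanced curve graph of Jia and Webb~\cite{JW}.)

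\smallskip
Section~\ref{sec:back} contains the definitions and the statements of Theorems~\ref{thm:main}, \ref{thm:group} and~\ref{thm:pair}. Section~\ref{sec:example} describes a linear example, which shows where the genus matters. Theorems~\ref{thm:group} and~\ref{thm:pair} are proved in Section~\ref{sec:proof}, apart from the compactness theorem, which occupies Section~\ref{sec:compact}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:tits}, and some open problems are listed in Section~\ref{sec:further}.

\section{Background and statement of results}
\label{sec:back}

Throughout, $M$ is a compact connected oriented surface of genus zero, possibly with boundary, with an area form of total area $1$. A diffeomorphism of $M$ is \emph{conservative} if it preserves orientation and area. Collapsing each boundary circle to a point gives a sphere $S$ with a non-atomic probability measure $\mu$ of full support, and conservative diffeomorphisms will be regarded as homeomorphisms of $S$. The free group of rank two is denoted by $F_2$.

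\begin{Theorem}
\label{thm:main}
Let $\Gamma$ be a group of real-analytic conservative diffeomorphisms of $M$.
\begin{enumerate}[a)]
\item If some element of $\Gamma$ has positive topological entropy, then $\Gamma$ is virtually cyclic or contains $F_2$.
\item If $\partial M\neq\emptyset$, then $\Gamma$ is virtually abelian or contains $F_2$. The same is true when $M$ is the sphere, except possibly if every element of infinite order has at most two periodic points.
\end{enumerate}
\end{Theorem}

Part b) comes from part a) and the theorem of Franks and Handel, which is recalled in Section~\ref{sec:tits}. Part a) comes from two results which do not need analyticity. Their statements require some definitions.

Let $p$ be a hyperbolic fixed saddle of $f$ in the interior of $M$, with positive eigenvalues. Its invariant manifolds $W^u(p)$ and $W^s(p)$ are injectively immersed lines. A \emph{segment} of such a line is the image of a compact interval, and an \emph{open segment} is the image of a bounded open interval.

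\begin{Definition}
The saddle $p$ is \emph{inaccessible} if each of its four branches contains a transverse homoclinic point. The closure of $W^u(p)$ is denoted by $K(p)$.
\end{Definition}

The word is borrowed from a similar notion in~\cite{dCP}. By Katok's theorem~\cite{Ka1,KH}, a $C^{1+\alpha}$ diffeomorphism of a compact surface with positive entropy has a power with a Smale horseshoe. Any periodic point of the horseshoe which is accumulated by the horseshoe along all four branches is an inaccessible saddle of a further power, and all but finitely many periodic points have this property.

A \emph{continuum} is a non-empty compact connected set. A \emph{chart} is a homeomorphism from $(-1,1)^2$ onto an open subset of $S$, and its \emph{midline} is the image of $\{x=0\}$.

\begin{Definition}
A continuum $C$ \emph{crosses} an invariant manifold $W$ if there is a chart, whose midline is an open segment of $W$, which contains a subcontinuum of $C$ with points on both sides of the midline. An invariant manifold crosses $W$ if one of its segments does. Inaccessible saddles $p$ of $f$ and $q$ of $g$ are \emph{linked} if one of $W^u(q),W^s(q)$ crosses one of $W^u(p),W^s(p)$.
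\end{Definition}

By the Schoenflies theorem, a cross-cut of a Jordan domain is the midline of a chart onto that domain. It follows that crossing is a symmetric relation between invariant manifolds. Indeed, an arc which goes from one side of a midline to the other contains a cross-cut of a thin rectangle around the midline, and the midline has points on both sides of this cross-cut.

\begin{Theorem}
\label{thm:group}
Let $\Gamma$ be a group of conservative $C^1$ diffeomorphisms of $M$, and let $p$ be an inaccessible saddle of an element of $\Gamma$. Then either $\Gamma$ contains $F_2$, or a subgroup of finite index leaves $K(p)$ invariant and acts on it through a virtually cyclic group.
\end{Theorem}

Theorem~\ref{thm:group} rests in turn on the analogue of the dichotomy for pseudo-Anosov classes.

\begin{Theorem}
\label{thm:pair}
Let $f,g$ be conservative $C^1$ diffeomorphisms of $M$ with linked inaccessible saddles $p,q$. Then either $f^n$ and $g^n$ freely generate a free group for all large $n$, or $K(p)=K(q)$ and $f^i=g^j$ on this set for some non-zero integers $i,j$.
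\end{Theorem}

Besides the basic theory of hyperbolic sets~\cite{KH}, the proofs use the following classical results.
\begin{enumerate}[a)]
\item The quotient of the sphere by a non-trivial upper semi-continuous decomposition into non-separating continua is a sphere (Moore~\cite{Moo}).
\item A locally compact group which acts continuously and faithfully on a connected surface is a Lie group (Montgomery and Zippin~\cite{MZ}).
\item A non-compact connected Lie group has a closed subgroup isomorphic to $\R$ (Malcev and Iwasawa~\cite{Iw}).
\item A compact group of homeomorphisms of the sphere is conjugate to a subgroup of $\mathrm{O}(3)$ (Ker\'ekj\'art\'o, see~\cite{Ko}).
\item A recurrent point of a continuous flow on the sphere is fixed or periodic (Poincar\'e and Bendixson, see~\cite{Ha}).
\end{enumerate}

\section{An example}
\label{sec:example}

Let $f$ be the automorphism of the torus given by a matrix in $\mathrm{SL}(2,\Z)$ with eigenvalues $\lambda>1>\lambda^{-1}$. Let $g$ be its conjugate under translation by a point $v$ of infinite order. The two maps have the same invariant foliations. They have no common power, since $f^i=g^j$ would force $i=j$ and $f^i(v)=v$. They generate a metabelian group, which cannot contain $F_2$. So Theorems~\ref{thm:main}a) and~\ref{thm:pair} are false on the torus.

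Part of the proof does survive there. The maps $f^{-n}g^n$ are the translations by $f^{-n}(v)-v$, so they form a relatively compact family of symmetries of the two foliations. What fails is that these symmetries are not isolated. The quotient of the torus by $x\mapsto -x$ is a sphere, on which $f$ induces a pseudo-Anosov map, and only four translations descend to it. The group of area-preserving symmetries of the two foliations is then virtually cyclic. Both phenomena, compactness and discreteness, will be established on the sphere for an arbitrary inaccessible saddle.

The example also shows how to measure continua when no flat structure is available. Let $R$ be a small square around the origin with sides along the foliations, and let $C$ be an unstable arc of length $\ell$. The largest $n$ for which $f^{-n}(C)$ runs all the way across $R$ is $\log_\lambda\ell$, up to a bounded error. This integer makes sense in general.

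Finally, analyticity cannot be dropped from Theorem~\ref{thm:main}a). A smooth map of positive entropy which is the identity on a disk commutes with every flow supported in that disk.

\section{Proofs of Theorems~\ref{thm:group} and~\ref{thm:pair}}
\label{sec:proof}

Here is an outline. If each invariant manifold of $p$ crosses each invariant manifold of $q$, a ping-pong argument gives a free group. Otherwise the two unstable manifolds may be assumed to run parallel, and a suitable power $f^{-m(n)}$ undoes the stretching caused by $g^n$. The maps $f^{-m(n)}g^n$ accumulate on isomorphisms between the tight models of $g$ and $f$. These isomorphisms are isolated, so the sequence is asymptotically periodic. This produces a map $f^{-i}g^j$ which can only slide points along an unstable manifold, and preservation of area rules out sliding.

\medskip
Fix a conservative $C^1$ diffeomorphism $f$ with an inaccessible saddle $p$, and write $W^u$, $W^s$ and $K$ for the associated sets. The first lemma is a case of Mather's accumulation lemma~\cite{Ma}. The proof is short and is included.

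\begin{Lemma}
\label{lem:accum}
$K$ is also the closure of $W^s$.
\end{Lemma}
\begin{proof}
By symmetry it is enough to show that $W^s\subset K$. Suppose not. Both branches of $W^s$ contain homoclinic orbits, so there is an open segment $I\subset W^s\setminus K$ with endpoints in $K$, and its iterates are pairwise disjoint. It is a cross-cut of a component $\Omega$ of $S\setminus K$. This component is an open disk, and $f^a(\Omega)=\Omega$ for some $a\ge1$ because area is preserved.

The cross-cuts $f^{an}(I)$ all divide $\Omega$ into two parts with the same two areas. Any two of them divide $\Omega$ into three parts. Since the middle part has positive area, the outer parts both have the smaller of the two areas. Thus $\Omega$ contains infinitely many disjoint sets of the same positive area, which is impossible.
\end{proof}

By the Hartman--Grobman theorem there are topological coordinates $(x,y)\in[-4,4]^2$ around $p$ in which $f(x,y)=(2x,y/2)$ for $|x|\le2$. Set $R=[-1,1]^2$. A set \emph{spans $R$ horizontally} if it contains a subcontinuum of $R$ which meets both vertical sides. Vertical spanning is defined similarly. For a continuum $C\subset S$ put
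\begin{align*}
u(C)&=\sup\{n\in\Z \mid f^{-n}(C)\text{ spans $R$ horizontally}\},\\
s(C)&=\sup\{n\in\Z \mid f^{n}(C)\text{ spans $R$ vertically}\},
\end{align*}
with values in $\Z\cup\{\pm\infty\}$, and put $|C|=\max\{u(C),s(C)\}$.

A planar continuum which meets two parallel lines contains a subcontinuum joining them within the strip they bound. Hence, if $C$ spans $R$ horizontally, so does $f(C)$. More precisely,
\begin{equation}
\label{eq:thin}
u(C)\ge n\ge1\ \Longrightarrow\ C\text{ contains a continuum in }[-2,2]\times[-2^{-n},2^{-n}]\text{ joining the lines }x=\pm2 .
\end{equation}
Statements about $u$ have counterparts for $s$, obtained by passing to $f^{-1}$. These will be used without comment.

A \emph{rectangle} is the image of $[-\frac12,\frac12]^2$ under a chart in which the lines $x=\pm\frac12$ are open segments of $W^s$ and the lines $y=\pm\frac12$ are open segments of $W^u$. By the inclination lemma, each segment of $W^u$ or $W^s$ is a $C^1$ limit of segments of the same manifold from both sides. So $p$, and every transverse homoclinic point, lies in the interior of arbitrarily small rectangles.

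\begin{Lemma}
\label{lem:size}
Let $C,D\subset S$ be continua.
\begin{enumerate}[a)]
\item $u(f(C))=u(C)+1$ and $s(f(C))=s(C)-1$.
\item If $C\cap D=\emptyset$ and $u(C),s(D)>-\infty$, then $u(C)+s(D)<0$.
\item The conditions $u(C)=+\infty$, $s(C)=+\infty$ and $C\supset K$ are equivalent.
\item $C$ crosses $W^s$ if and only if $u(C)>-\infty$. Moreover, given $\delta>0$ and a chart whose midline is an open segment of $W^s$, the function $u$ is bounded below on the continua in $[-1+\delta,1-\delta]^2$ which meet both $\{x\le-\delta\}$ and $\{x\ge\delta\}$.
\item Let $Q$ be a rectangle, and let $E\subset\Int Q$ and $E'\subset S\setminus Q$ be compact. Then $|\cdot|$ is bounded below on the continua which meet both $E$ and $E'$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part a) is immediate. Part b) follows from a), because a set spanning $R$ horizontally meets every set spanning it vertically. If $u(C)=+\infty$, then by~\eqref{eq:thin} every iterate of $C$ contains the horizontal axis of $R$. So $C\supset W^u$, and c) follows from Lemma~\ref{lem:accum}.

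A continuum which spans $R$ horizontally crosses $W^s$. For the rest of d), choose $N$ so that $f^N$ maps the midline of the chart into the vertical axis of $\Int R$. For small $\eta$, the set $T=[-\eta,\eta]\times[-1+\delta,1-\delta]$ is mapped by $f^N$ into $\Int R$, and only its midline is mapped to the vertical axis. The vertical sides of $T$ therefore go to compact subsets of opposite open halves of $R$. Each of the continua in question has a subcontinuum in $T$ joining these sides, so it spans $R$ horizontally after a bounded number of iterations.

For e), use the chart defining $Q$ and take $\delta$ small. A continuum meeting $E$ and $E'$ has a subcontinuum in $[-\frac12-\delta,\frac12+\delta]^2$ which joins the boundary of this square to $[-\frac12+\delta,\frac12-\delta]^2$. It crosses one of the four lines with margin $\delta$, and d) applies.
\end{proof}

A continuum is \emph{stable} if $u(C)=-\infty$, \emph{unstable} if $s(C)=-\infty$, and \emph{inert} if it is both. By Lemma~\ref{lem:size}e), every neighborhood $U$ of $p$ contains an open disk $V(U)\ni p$ such that $|\cdot|$ is bounded below on the continua which meet both $V(U)$ and $S\setminus U$. Put $V=V(R)$. Conversely, \eqref{eq:thin} shows that if $u(C)>-\infty$, then for all large $j$ the set $f^j(C)$ meets both $S\setminus R$ and any given neighborhood of $p$. Therefore
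\begin{equation}
\label{eq:test}
C\text{ is not inert}\iff\text{some iterate of $C$ meets both of the open sets $V$ and $S\setminus R$.}
\end{equation}

The next lemma adapts the construction of~\cite{dCP} to a single saddle. It is observed there that a continuum which crosses $W^u$ or $W^s$ carries entropy. So the decomposition below collapses all continua of zero entropy, together with any dynamics which cannot be seen from $p$.

\begin{Lemma}
\label{lem:model}
The maximal inert continua form an upper semi-continuous decomposition of $S$, whose quotient $X$ is a sphere. Let $\pi\colon S\to X$ be the projection.
\begin{enumerate}[a)]
\item For continua $C_n\subset S$, $\diam\pi(C_n)\to0$ if and only if $|C_n|\to-\infty$.
\item The saddle $p$ and its transverse homoclinic points are one-point fibers of $\pi$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $C,D$ be inert continua which intersect. If $C\cup D$ were not inert, some iterate $f^j(C\cup D)$ would meet $V(V)$ and $S\setminus R$. Say $f^j(C)$ meets $V(V)$. Being inert, it lies in $V$. Then $f^j(D)$ meets $V$, so it lies in $R$, a contradiction. Thus $C\cup D$ is inert.

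Suppose $C_n\to C$ in the Hausdorff metric. By~\eqref{eq:test}, if $C$ is not inert then $|C_n|$ is eventually bounded below. Conversely, if $|C_n|$ is bounded below then $C$ is not inert, since spanning is a closed condition. In particular limits of inert continua are inert. The union of all inert continua through a point is thus inert: its closure is the limit of an increasing sequence of finite unions. This gives the decomposition, its upper semi-continuity, and a). Part b) follows from Lemma~\ref{lem:size}e).

By Moore's theorem it remains to see that no fiber $Z$ separates $S$. Every component $\Omega$ of $S\setminus Z$ meets $K$. Otherwise $\overline\Omega$ would be a limit of continua disjoint from $K$, hence inert, and would be contained in $Z$. By Lemma~\ref{lem:accum}, $\Omega$ then contains an arc crossing $W^s$. So if there were two components, then for large $j$ their images under $f^j$ would both meet $V$ and $S\setminus R$. But $f^j(Z)$ is inert, so it misses one of these two connected sets.
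\end{proof}

The sphere $X$, with the induced homeomorphism $\hf$ and the measure $\nu=\pi_*\mu$, will be called the \emph{tight model} of $f$ at $p$. The measure $\nu$ has full support but may have atoms. Still, each $x\in X$ has neighborhoods $U$ with $\nu(U\setminus\{x\})$ as small as desired. Taking a Lebesgue number gives:
\begin{equation}
\label{eq:fiber}
\begin{gathered}
\text{for every $a>0$ there is $\delta>0$ such that any compact $E\subset S$ with}\\
\text{$\diam\pi(E)<\delta$ satisfies $\mu(E\setminus Z)<a$ for some fiber $Z$.}
\end{gathered}
\end{equation}

For a continuum $C\subset X$, the preimage $\pi^{-1}(C)$ is a continuum. Define $u(C)$, $s(C)$ and the words stable and unstable by means of this preimage. Lemmas~\ref{lem:size}a)--c) and~\ref{lem:model}a) then hold in $X$ as well. They show that a continuum $C\subset S$ is stable if and only if $\diam\hf^n(\pi(C))\to0$ as $n\to+\infty$. In particular $C$ is stable if and only if $\pi(C)$ is. Short segments of $W^s$ through two different transverse homoclinic points provide
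\begin{equation}
\label{eq:tau}
\text{stable continua $\tau,\tau'$ with $s(\tau),s(\tau')>-\infty$ and $\pi(\tau)\cap\pi(\tau')=\emptyset$.}
\end{equation}

\begin{Definition}
An \emph{isomorphism} of tight models is a measure-preserving homeomorphism which, together with its inverse, takes stable continua to stable continua and unstable continua to unstable continua. It is not required to be a conjugacy. The isomorphisms from $X$ to itself form a group $\Aut(X)$, which is given the uniform topology.
\end{Definition}

The compactness theorem is needed in two settings, which have the same proof. Let $X_1,X_2$ be the tight models of two maps at inaccessible saddles. In the first setting $Y_1=Y_2=S$, and $\pi_k\colon Y_k\to X_k$ is the projection. In the second $Y_k=X_k$, and $\pi_k$ is the identity. In both, $f_k$ denotes the map on $Y_k$, and the functions $u,s$ on $Y_k$ are those of $f_k$.

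A \emph{block} in $Y_k$ is the preimage under $\pi_k$ of a closed disk. A homeomorphism $\psi\colon Y_1\to Y_2$ is \emph{admissible} if it preserves the measure and, modulo sets of measure zero, takes the family of fibers of $\pi_1$ of positive measure onto the corresponding family for $\pi_2$. In the second setting this last condition is automatic.

\begin{Lemma}
\label{lem:compact}
\begin{enumerate}[a)]
\item Given blocks $D,D'\subset Y_1$, there is $c$ such that, for every admissible $\psi$, the numbers $u(\psi(D))$ and $s(\psi(D'))$ are finite and
\[|u(\psi(D))+s(\psi(D'))|\le c .\]
\item Let $\psi_i$ be admissible, with $u(\psi_i(D))$ bounded for some block $D$. Suppose that $u(\psi_i(C))\to-\infty$ for every stable continuum $C$ and $s(\psi_i(C))\to-\infty$ for every unstable continuum $C$, and that the maps $\psi_i^{-1}$ also have these two properties. Then there is an isomorphism $A\colon X_1\to X_2$ such that, along a subsequence,
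\[\pi_2\circ\psi_i\to A\circ\pi_1\quad\text{and}\quad\pi_1\circ\psi_i^{-1}\to A^{-1}\circ\pi_2\quad\text{uniformly.}\]
\end{enumerate}
\end{Lemma}

The proof is given in the next section. Its first consequence is the discreteness seen in Section~\ref{sec:example}.

\begin{Lemma}
\label{lem:discrete}
The group $\Aut(X)$ is discrete, and the subgroup generated by $\hf$ has finite index.
\end{Lemma}
\begin{proof}
By Lemma~\ref{lem:compact}b), a subset of $\Aut(X)$ is relatively compact if $u(A(B))$ is bounded on it for some closed disk $B$. Since $u(\hf^kA(B))=u(A(B))+k$, the powers of $\hf$ translate a compact set over the whole group. It is therefore enough to prove discreteness.

Fix disjoint closed disks $B,B'$. For $A$ near the identity, $A(B)$ misses $B'$, so $u(A(B))<-s(B')$ and $s(A(B))<-u(B')$. By Lemma~\ref{lem:compact}a), $u(A(B))$ is bounded near the identity. Hence $\Aut(X)$ is locally compact, and so it is a Lie group. Let $L$ be its identity component.

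A non-trivial one-parameter subgroup of $L$ is a flow on the sphere preserving a measure of full support. It has a recurrent point which is not fixed, hence a periodic orbit, hence an invariant closed disk. By the first paragraph it is relatively compact. Thus $L$ has no closed subgroup isomorphic to $\R$, and it is compact.

If $L$ is non-trivial, it is conjugate to $\mathrm{SO}(2)$ or $\mathrm{SO}(3)$. Now $\hf$ normalizes $L$ and fixes $\pi(p)$. So in both cases it normalizes a circle group of rotations: $L$ itself, or the stabilizer of $\pi(p)$. Then $\hf^2$ permutes the invariant closed disks around one pole of these rotations. The disks have distinct measures, so $\hf^2(B)=B$ for each such disk $B$. This contradicts $u(\hf^2(B))=u(B)+2$, since $u(B)$ is finite.
\end{proof}

The following lemma returns from the model to the surface.

\begin{Lemma}
\label{lem:slide}
Let $k$ be a conservative $C^1$ diffeomorphism and put $k_n=f^{-n}kf^n$. If $\pi\circ k_n\to\pi$ uniformly as $n\to+\infty$, then $k$ is the identity on $K$.
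\end{Lemma}
\begin{proof}
First, $k$ maps segments of $W^u$ to segments of $W^u$. Indeed, if $\sigma$ is a segment, then the sets $f^{-n}k(\sigma)=k_nf^{-n}(\sigma)$ converge to $\pi(p)$ after projection. By Lemma~\ref{lem:model}b) they converge to $p$, so they eventually lie in the local unstable manifold of $p$.

Let $z$ be a transverse homoclinic point, put $z_j=f^j(z)$, and let $\Lambda$ be the hyperbolic set formed by $p$ and the $z_j$, $j\in\Z$. It is a compact set of one-point fibers, so $k_n\to\mathrm{id}$ uniformly on $\Lambda$. Fix a small $\veps>0$. As $K$ is invariant, $k$ may be replaced by one of the $k_n$, and so it may be assumed that every $k_n$ with $n\ge0$ moves points of $\Lambda$ by less than $\veps$. Then the backward orbits of $w$ and $k(w)$ stay $\veps$-close for $w\in\Lambda$. That is, $k(w)$ lies in the local unstable manifold $W^u_\veps(w)$.

Suppose that $k(y)\ne y$ for some $y\in W^u$. Choose a segment $\beta\subset W^u$ with $p$ and $y$ in its interior, and a segment $\sigma$ with $\beta$, $k(\beta)$ and $W^u_\veps(p)$ in its interior. By the inclination lemma there are, for large $j$, pairwise disjoint segments $\sigma_j\supset W^u_\veps(z_j)$ of $W^u$ which converge to $\sigma$ in the $C^1$ topology. Let $\beta_j\subset\sigma_j$ be segments through $z_j$ which converge to $\beta$. The segment $k(\beta_j)$ meets $\sigma_j$ at $k(z_j)$ and stays away from the endpoints of $\sigma_j$. Hence $k(\beta_j)\subset\sigma_j$.

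Let $\gamma$ be a short $C^1$ arc through $y$, transverse to $\sigma$. Then $k(\gamma)$ is disjoint from $\gamma$ and is transverse to $\sigma$ at $k(y)$. For large $j$, the segment $\sigma_j$ meets $\gamma$ in a single point $y_j\in\beta_j$, and meets $k(\gamma)$ only at $k(y_j)$. Let $c$ be the closed curve which follows $\gamma$ from $y_j$ to $y_{j+1}$ and returns along $W^u$. In the cycle $k(c)-c$ the long segments of $W^u$ cancel. What remains is a Jordan curve, made of subarcs of $\gamma$, $\sigma_j$, $k(\gamma)$ and $\sigma_{j+1}$.

On the sphere, the winding number of a piecewise $C^1$ cycle about the points of its complement is defined up to an additive integer. Its integral with respect to $\mu$ is an element of $\R/\Z$, which is additive in the cycle and invariant under $k$. It therefore vanishes for $k(c)-c$. But it does not vanish for a Jordan curve, since each side has area strictly between $0$ and $1$. So $k$ fixes every point of $W^u$, and hence of $K$.
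\end{proof}

\medskip
From now on $g$ is a second conservative $C^1$ diffeomorphism, with an inaccessible saddle $q$. Subscripts distinguish the objects attached to $f$ and to $g$, except that $R$ and $V$ still refer to $f$.

\begin{Lemma}
\label{lem:free}
If each of $W^u(p),W^s(p)$ crosses each of $W^u(q),W^s(q)$, then $f^n$ and $g^n$ freely generate a free group for all large $n$.
\end{Lemma}
\begin{proof}
Some segment of $W^u(p)$ lies in a chart whose midline is an open segment of $W^s(q)$, and has its endpoints on opposite sides of the midline. By~\eqref{eq:thin}, any continuum $C$ with $u_f(C)$ large enough has a subcontinuum which runs from end to end of a thin tube around this segment. Lemma~\ref{lem:size}d) then bounds $u_g(C)$ from below. The other crossings are treated in the same way. So there are $N,c$ such that
\[|C|_f\ge N\ \Rightarrow\ u_g(C),s_g(C)\ge-c,\qquad |C|_g\ge N\ \Rightarrow\ u_f(C),s_f(C)\ge-c .\]

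Let $C_0$ be an arc which crosses all four manifolds. Since $K(p)$ and $K(q)$ contain Jordan curves, the numbers $u_f(C_0)$, $s_f(C_0)$, $u_g(C_0)$, $s_g(C_0)$ are finite. Increase $c$ and $N$ so that they lie in $[-c,N)$, and let $n\ge N+c$.

If $u_f(C),s_f(C)\ge-c$, then $|f^{rn}(C)|_f\ge N$ for every $r\neq0$, and likewise for $g$. By induction, each non-trivial reduced word $w$ in $f^n,g^n$ satisfies $|w(C_0)|_f\ge N$ or $|w(C_0)|_g\ge N$. Hence $w(C_0)\ne C_0$.
\end{proof}

By Lemma~\ref{lem:accum}, both $W^u(q)$ and $W^s(q)$ are dense in $K(q)$. It follows from~\eqref{eq:test} that $p$ and $q$ are linked if and only if $K(q)$ is not inert for $f$. In that case \emph{each} of $W^u(q),W^s(q)$ crosses one of $W^u(p),W^s(p)$. The same holds with $p$ and $q$ exchanged.

\begin{Lemma}
\label{lem:parallel}
Suppose that $p$ and $q$ are linked and that $W^u(p)$ does not cross $W^u(q)$. Then:
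\begin{enumerate}[a)]
\item $u_f$ is unbounded above on the segments of $W^u(q)$, and $K(p)=K(q)$;
\item $f$ and $g$ have the same unstable continua in $S$;
\item $\pi_f$ and $\pi_g$ have the same fibers of positive measure, modulo sets of measure zero.
\end{enumerate}
\end{Lemma}
\begin{proof}
a) The manifold $W^u(p)$ must cross $W^s(q)$, so $s_f(K(q))>-\infty$. For all large $j$, the set $f^{-j}(K(q))$ thus meets $V$ and $S\setminus R$. The same is then true of $f^{-j}(\sigma_j)$ for some segment $\sigma_j\subset W^u(q)$, so $|f^{-j}(\sigma_j)|_f\ge-c$ with $c$ independent of $j$. Since $s_f(\sigma_j)=-\infty$, this means that $u_f(\sigma_j)\ge j-c$. Lemma~\ref{lem:size}c) gives $K(q)\supset K(p)$, and the hypotheses are symmetric.

b) Suppose that $f^m(C)$ spans $R$ vertically. By a) and~\eqref{eq:thin}, $f^m(W^u(q))$ contains a cross-cut of $(-2,2)^2$ which separates the top of $R$ from its bottom. So $C$ crosses $W^u(q)$. The converse holds by symmetry.

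c) Let $Z$ be a fiber of $\pi_f$ with $\mu(Z)>0$. By b) it is unstable for $g$, so $\diam\pi_g(g^{-n}(Z))\to0$. Since $g$ permutes the fibers of $\pi_g$, \eqref{eq:fiber} shows that for each $a>0$ one such fiber $Z'$ has $\mu(Z\setminus Z')<a$. For $a<\mu(Z)/2$ this fiber does not depend on $a$, so $\mu(Z\setminus Z')=0$. By symmetry $Z'$ is contained, up to measure zero, in a fiber of $\pi_f$, which can only be $Z$.
\end{proof}

\medskip\noindent
\emph{Proof of Theorem~\ref{thm:pair}.} By Lemma~\ref{lem:free} it may be assumed that one of the four crossings is absent. After replacing $f$ or $g$ by its inverse, the hypotheses of Lemma~\ref{lem:parallel} hold. By part c) of that lemma, all maps $f^{-m}g^n$ are admissible in the first setting, with $X_1=X_g$ and $X_2=X_f$. Let $D$ be a block for $g$ with $q$ in its interior, and put
\[m(n)=u_f(g^n(D)),\qquad \varphi_n=f^{-m(n)}g^n\qquad(n\ge0).\]
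The number $m(n)$ is finite by Lemma~\ref{lem:compact}a), and $u_f(\varphi_n(D))=0$. Also $m(n)\to+\infty$ by Lemma~\ref{lem:parallel}a), because $g^n(D)$ eventually contains any given segment of $W^u(q)$.

The remaining hypotheses of Lemma~\ref{lem:compact}b) are now checked. By Lemma~\ref{lem:parallel}b), $\varphi_n$ and $\varphi_n^{-1}$ take unstable continua to unstable continua. Let $C$ be stable for $g$, and let $\tau,\tau'$ be as in~\eqref{eq:tau} for $g$. For large $n$, $g^n(C)$ misses $\tau$ or $\tau'$. These two continua are not unstable for $g$, so they are not unstable for $f$, and Lemma~\ref{lem:size}b) bounds $u_f(g^n(C))$ from above. Hence $u_f(\varphi_n(C))\to-\infty$. The argument for $\varphi_n^{-1}=g^{-n}f^{m(n)}$ is the same.

So every subsequence of $(\varphi_n)$ has a further subsequence converging, in the sense of Lemma~\ref{lem:compact}b), to an isomorphism $X_g\to X_f$. The set of limits is compact, by a diagonal argument, and discrete, by Lemma~\ref{lem:discrete}. It is therefore finite, and it contains isomorphisms $A_n$ such that the uniform distances
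\[d(\pi_f\circ\varphi_n,\,A_n\circ\pi_g)\quad\text{and}\quad d(\pi_g\circ\varphi_n^{-1},\,A_n^{-1}\circ\pi_f)\]
tend to $0$.

Put $d_n=m(n+1)-m(n)$. This equals $u_f(\varphi_n(g(D)))$, so it is bounded by Lemma~\ref{lem:compact}a). Now $\varphi_{n+1}=f^{-d_n}\varphi_ng$, and only finitely many isomorphisms are involved. It follows that
\[A_{n+1}=\hf^{-d_n}A_n\,\hg\qquad\text{for all large }n .\]
Choose large $n_1<n_2$ with $A_{n_1}=A_{n_2}$ and $m(n_1)<m(n_2)$. Set $i=m(n_2)-m(n_1)$ and $j=n_2-n_1$. The relation $\hf^iA_n=A_n\hg^j$ holds for $n=n_1$, and hence for all $n\ge n_1$.

Finally let $k=f^{-i}g^j$. Then $g^{-n}kg^n=\varphi_n^{-1}f^{-i}\varphi_n\,g^j$. The composition of this map with $\pi_g$ is uniformly asymptotic to $A_n^{-1}\hf^{-i}A_n\hg^j\circ\pi_g=\pi_g$. By Lemma~\ref{lem:slide}, applied to $g$, the map $k$ is the identity on $K(q)=K(p)$. \qed

\medskip\noindent
\emph{Proof of Theorem~\ref{thm:group}.} Let $p$ be an inaccessible saddle of $f\in\Gamma$, write $K=K(p)$, and assume that $\Gamma$ does not contain $F_2$. For $h\in\Gamma$, the point $h(p)$ is an inaccessible saddle of $hfh^{-1}$, and $K(h(p))=h(K)$.

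Fix a rectangle $Q$ of area less than $1/2$, and suppose that the interiors of $Q$ and $h(Q)$ intersect. If $h(Q)=Q$, then $\partial h(Q)$ is not inert. If $h(Q)\ne Q$, then neither disk contains the other and their union is not $S$. In that case $\partial h(Q)$ meets both $\Int Q$ and $S\setminus Q$, and again it is not inert. Since $\partial h(Q)\subset h(K)$, the saddles $p$ and $h(p)$ are linked, and Theorem~\ref{thm:pair} gives $h(K)=K$. Consequently, elements of $\Gamma$ which send $K$ to different sets send $\Int Q$ to disjoint sets. The stabilizer $\Gamma_K$ of $K$ thus has index at most $1/\mu(Q)$.

Let $h\in\Gamma_K$, and put $g=hfh^{-1}$ and $q=h(p)$. Then $K(q)=K$ is not inert, so $p$ and $q$ are linked, and $f^i=g^j$ on $K$ with $i,j\ne0$. Suppose that $i$ and $j$ have the same sign. Segments of $W^s(q)\subset K$ then shrink under a positive power of $f$, so they do not cross $W^s(p)$. Likewise $W^u(q)$ does not cross $W^u(p)$. By Lemma~\ref{lem:parallel}b), applied to $f,g$ and to their inverses, $f$ and $g$ have the same stable continua and the same unstable continua. In other words, $h$ preserves both of these families. If the signs are opposite, the same argument shows that $h$ exchanges them.

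A subgroup $\Gamma'\subset\Gamma_K$ of index at most $2$ therefore preserves both families. It permutes the fibers of $\pi$ and acts on $X$ by isomorphisms. Its image in $\Aut(X)$ is virtually cyclic by Lemma~\ref{lem:discrete}. An element which acts trivially on $X$ satisfies the hypothesis of Lemma~\ref{lem:slide}, so it acts trivially on $K$. \qed

\section{Proof of Lemma~\ref{lem:compact}}
\label{sec:compact}

Only Lemma~\ref{lem:size}a)--c), Lemma~\ref{lem:model}a), \eqref{eq:fiber} and~\eqref{eq:tau} are used, and these hold in both settings. The measure on $Y_k$ is written $\mu$.

\medskip\noindent
\emph{Proof of part a).} Let $D\subset Y_1$ be a block. The measure on $X_1$ has full support, so $\mu(D\setminus Z)$ has a positive lower bound $a$ as $Z$ ranges over the fibers of $\pi_1$. Let $\delta$ correspond to $a$ in~\eqref{eq:fiber} for $Y_2$. Then
\[\diam\pi_2(\psi(D))\ge\delta\]
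for every admissible $\psi$. Otherwise $\psi(D)$ would lie in one fiber of $\pi_2$ up to measure less than $a$, and by admissibility the same would be true of $D$ and $\pi_1$.

The maps $f_2^k\psi$ are admissible too. By Lemma~\ref{lem:model}a) there is an integer $c(D)$, independent of $\psi$, such that
\[\max\{u(\psi(D))+k,\ s(\psi(D))-k\}\ge-c(D)\qquad\text{for all }k\in\Z .\]
By Lemma~\ref{lem:size}c), neither $u(\psi(D))$ nor $s(\psi(D))$ is $-\infty$. Every block is disjoint from some other block, so both numbers are finite by Lemma~\ref{lem:size}b). Taking $k=-c(D)-1-u(\psi(D))$ gives
\[u(\psi(D))+s(\psi(D))\ge-2c(D)-1 .\]

If $D$ and $D'$ are disjoint blocks, it follows that
\[u(\psi(D))<-s(\psi(D'))\le u(\psi(D'))+2c(D')+1,\]
and the same holds with $D$ and $D'$ exchanged. So $u(\psi(D))-u(\psi(D'))$ and $u(\psi(D))+s(\psi(D'))$ are bounded independently of $\psi$. Any two blocks are joined by a finite chain of blocks in which consecutive ones are disjoint, and the general case follows. \qed

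\medskip\noindent
\emph{Proof of part b).} By a), $u(\psi_i(D))$ and $s(\psi_i(D))$ are bounded for every block $D$. A stable or unstable continuum $C\subset Y_1$ has $\pi_1(C)\ne X_1$, so it misses some block. By Lemma~\ref{lem:size}b),
\begin{equation}
\label{eq:above}
u(\psi_i(C))\text{ and }s(\psi_i(C))\text{ are bounded above for every stable or unstable }C .
\end{equation}

Fix a block $E_0\subset Y_2$ and put $m_i=u(\psi_i^{-1}(E_0))$. By a), every block $E\subset Y_2$ satisfies $u(\psi_i^{-1}(E))=m_i+O(1)$ and $s(\psi_i^{-1}(E))=-m_i+O(1)$. The main step is the following claim about continua $T_i\subset Y_1$:
\begin{equation}
\label{eq:claim}
\begin{gathered}
\text{if $u(\psi_i(T_i))\to-\infty$ and $s(\psi_i(T_i))$ is bounded above,}\\
\text{then $s(T_i)+m_i$ is bounded above for large $i$.}
\end{gathered}
\end{equation}
To prove it, fix disjoint closed disks $B,B'\subset X_2$. By Lemma~\ref{lem:model}a) there is $j$ such that, for all large $i$, the diameter of $\pi_2f_2^j\psi_i(T_i)$ is less than the distance from $B$ to $B'$. So $\psi_i(T_i)$ misses one of the two blocks $f_2^{-j}\pi_2^{-1}(B)$ and $f_2^{-j}\pi_2^{-1}(B')$. If $E$ is that block, then $T_i$ misses $\psi_i^{-1}(E)$, and Lemma~\ref{lem:size}b) gives $s(T_i)+u(\psi_i^{-1}(E))<0$. This proves~\eqref{eq:claim}. It also holds along any subsequence, and with $u,s,m_i$ replaced by $s,u,-m_i$.

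Let $\tau,\tau'\subset Y_1$ be as in~\eqref{eq:tau}. By~\eqref{eq:above}, the claim applies to the constant sequence $T_i=\tau$ and shows that $m_i$ is bounded above. Its counterpart, applied to an unstable continuum with $u>-\infty$, shows that $m_i$ is bounded below. Hence the inverses $\psi_i^{-1}$ satisfy all the hypotheses made on the $\psi_i$.

Now let $C_i\subset Y_1$ be continua with $\diam\pi_1(C_i)\to0$. For each fixed $n$, the continua $f_1^{-n}(\tau)$ and $f_1^{-n}(\tau')$ are stable and have disjoint projections. So there are integers $n_i\to\infty$, growing slowly, such that for large $i$ one of $f_1^{-n_i}(\tau),f_1^{-n_i}(\tau')$, say $T_i$, is disjoint from $C_i$, and such that $u(\psi_i(T_i))\to-\infty$. Since $s(T_i)\to+\infty$ and $m_i$ is bounded, \eqref{eq:claim} forces $s(\psi_i(T_i))\to+\infty$. Then Lemma~\ref{lem:size}b) gives $u(\psi_i(C_i))\to-\infty$. In the same way $s(\psi_i(C_i))\to-\infty$. This shows that
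\[\diam\pi_1(C_i)\to0\ \Longrightarrow\ \diam\pi_2(\psi_i(C_i))\to0,\]
and the corresponding statement holds for the inverses.

Two points of $Y_1$ with nearby projections lie in a continuum with small projection, namely the preimage of a short arc. The usual Arzel\`a--Ascoli argument therefore gives continuous maps $A\colon X_1\to X_2$ and $A'\colon X_2\to X_1$ such that $\pi_2\circ\psi_i\to A\circ\pi_1$ and $\pi_1\circ\psi_i^{-1}\to A'\circ\pi_2$ uniformly along a subsequence. These maps are inverse to each other and preserve the measure.

Finally, let $C\subset X_1$ be stable and put $\tilde C=\pi_1^{-1}(C)$. By hypothesis and~\eqref{eq:above} there is $c$ such that, for each $j$, $|f_2^j\psi_i(\tilde C)|\le c-j$ for all large $i$. Letting $i\to\infty$ and then $j\to\infty$, Lemma~\ref{lem:model}a) shows that the forward iterates of $A(C)$ have diameters tending to $0$. So $A(C)$ is stable. Unstable continua and the map $A^{-1}$ are handled identically. \qed

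\section{Proof of Theorem~\ref{thm:main}}
\label{sec:tits}

For part a), assume that $\Gamma$ does not contain $F_2$. By Katok's theorem some element has an inaccessible saddle $p$. By Theorem~\ref{thm:group}, a subgroup of finite index acts on $K(p)$ through a virtually cyclic group, so it is enough to show that this action is faithful. Segments of $W^u(p)$ accumulate on the local unstable manifold of $p$. In analytic coordinates near $p$, every short line segment transverse to that manifold thus meets $K(p)$ in a set with an interior accumulation point. An analytic map which fixes $K(p)$ pointwise fixes all these line segments pointwise, and so it is the identity. This proves a).

Part b) uses the following theorem of Franks and Handel~\cite{FH}. \emph{Let $\Gamma$ be a group of real-analytic conservative diffeomorphisms of $M$. If $\Gamma$ contains an element of infinite order and zero entropy with more than $\chi(M)$ periodic points, then $\Gamma$ is virtually abelian or contains $F_2$.}

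Suppose that $\Gamma$ is not virtually abelian and does not contain $F_2$. By this theorem and part a), every element of infinite order has at most $\chi(M)$ periodic points. On the sphere this is the excluded case. So let $\partial M\ne\emptyset$, and let $\Gamma_0$ be the subgroup of finite index which preserves each boundary circle.

A non-trivial element of $\Gamma_0$ of finite order is conjugate on $S$ to a rotation, so it can exist only if $M$ has at most two boundary circles. It fixes no point of $\partial M$, because it is an orientation-preserving isometry of an averaged metric. Hence, if $\chi(M)<0$, the group $\Gamma_0$ is trivial.

If $M$ is the annulus, elements of infinite order have no periodic points. If $M$ is the disk, they have at most one, and it lies in the interior: by Brouwer's translation theorem, a conservative homeomorphism of the open disk has a fixed point. In both cases $\Gamma_0$ acts freely on a boundary circle, so it is abelian by H\"older's theorem (see~\cite{Gh}). This contradiction completes the proof. \qed

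\medskip
Analyticity was used in part a) only to make the action on $K(p)$ faithful. Suppose instead that $f$ is $C^{1+\alpha}$, has positive entropy, and is topologically mixing. A component of $S\setminus K(p)$ would be periodic, hence dense. This is impossible, since it lies on one side of the boundary of each rectangle. So $K(p)=S$, and every group of conservative $C^1$ diffeomorphisms which contains $f$ is virtually cyclic or contains $F_2$.

\section{Problems for further research}
\label{sec:further}

Three problems are left open by these results.
\begin{enumerate}[a)]
\item On the sphere there remain the groups in which every element of infinite order has at most two periodic points. They include all subgroups of $\mathrm{SO}(3)$, for which the alternative follows from Tits's theorem. Is such a group virtually abelian whenever it does not contain $F_2$?
\item In positive genus the example of Section~\ref{sec:example} must be allowed for. Is it essentially the only one? That is, if a real-analytic conservative group has an element of positive entropy, does not contain $F_2$ and is not virtually cyclic, must it be a solvable group acting on the torus? The Poincar\'e--Bendixson argument in Lemma~\ref{lem:discrete} and the winding numbers in Lemma~\ref{lem:slide} would both need substitutes.
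\item In mapping class groups, the exponent needed to generate a free group can be bounded in terms of the surface alone. For diffeomorphisms, can the exponent $n$ in Theorem~\ref{thm:pair} be bounded in terms of the entropies and the $C^r$ norms of $f$ and $g$?
\end{enumerate}

\begin{thebibliography}{CGLT}

\bibitem[BHW]{BHW} J.~Bowden, S.~Hensel and R.~Webb, \emph{Towards the boundary of the fine curve graph}, preprint, 2024.

\bibitem[BdCH]{BdCH} P.~Boyland, A.~de Carvalho and T.~Hall, \emph{Unimodal measurable pseudo-Anosov maps}, arXiv:2306.16059.

\bibitem[CGLT]{CGLT} S.~Crovisier, A.~Garc\'ia-Sassi, Y.~Lima and F.~Tal, \emph{Measures of maximal entropy for monotone factors of smooth surface diffeomorphisms}, arXiv:2611.07236.

\bibitem[dCP]{dCP} A.~de Carvalho and M.~Paternain, \emph{Monotone quotients of surface diffeomorphisms}, arXiv:math/0211050.

\bibitem[FH]{FH} J.~Franks and M.~Handel, \emph{Some virtually abelian subgroups of the group of analytic symplectic diffeomorphisms of a surface}, J. Mod. Dyn. \textbf{7} (2013), 369--394.

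\bibitem[GT]{GT} A.~Garc\'ia-Sassi and F.~Tal, \emph{Essential factors for surface homeomorphisms}, arXiv:2610.16743.

\bibitem[Gh]{Gh} \'E.~Ghys, \emph{Groups acting on the circle}, Enseign. Math. \textbf{47} (2001), 329--407.

\bibitem[Ha]{Ha} O.~H\'ajek, \emph{Dynamical systems in the plane}, Academic Press, 1968.

\bibitem[HX]{HX} S.~Hurtado and J.~Xue, \emph{Global rigidity of some abelian-by-cyclic group actions on $\mathbb T^2$}, Geom. Topol. \textbf{25} (2021).

\bibitem[Iv]{Iv} N.~V.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem[Iw]{Iw} K.~Iwasawa, \emph{On some types of topological groups}, Ann. of Math. \textbf{50} (1949), 507--558.

\bibitem[JW]{JW} Y.~Jia and R.~Webb, preprint on the $\veps$-balanced curve graph of the sphere.

\bibitem[Ka1]{Ka1} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980), 137--173.

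\bibitem[Ka2]{Ka2} A.~Katok, \emph{Hyperbolic measures and commuting maps in low dimension}, Discrete Contin. Dynam. Systems \textbf{2} (1996), 397--411.

\bibitem[KH]{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.

\bibitem[Ko]{Ko} B.~Kolev, \emph{Sous-groupes compacts d'hom\'eomorphismes de la sph\`ere}, Enseign. Math. \textbf{52} (2006), 193--214.

\bibitem[La]{La} S.~Lamy, \emph{L'alternative de Tits pour $\mathrm{Aut}[\mathbb C^2]$}, J. Algebra \textbf{239} (2001), 413--437.

\bibitem[Ma]{Ma} J.~N.~Mather, \emph{Invariant subsets for area preserving homeomorphisms of surfaces}, in: Mathematical analysis and applications, Part B, Academic Press, 1981, 531--562.

\bibitem[Mc]{Mc} J.~McCarthy, \emph{A ``Tits-alternative'' for subgroups of surface mapping class groups}, Trans. Amer. Math. Soc. \textbf{291} (1985), 583--612.

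\bibitem[MZ]{MZ} D.~Montgomery and L.~Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem[Moo]{Moo} R.~L.~Moore, \emph{Concerning upper semi-continuous collections of continua}, Trans. Amer. Math. Soc. \textbf{27} (1925), 416--428.

\bibitem[Ti]{Ti} J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972), 250--270.

\end{thebibliography}

\end{document}
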